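\documentclass[oneside]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3.25cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{Tr}
\title{Crystalline Order in the Quantum Dimer Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the ground state of the Rokhsar--Kivelson quantum dimer model on
the square lattice is a crystal for every $V\le 0$, including the purely kinetic
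model $V=0$. The height function has bounded fluctuations, a local order
parameter has long-range order, and every ergodic periodic ground state breaks
translation symmetry. The earlier rigorous result requires an attraction that
dominates the kinetic term. We adapt the mechanism found by Crawford, Ng and
Starr for the emptiness formation probability: because of imaginary time, a tilt
in a box of side $R$ has a cost of order $R^3$. The proof combines reflection
positivity with the insertion of short excursions into a Poisson path integral.
\end{abstract}

\section{Introduction and Main Results.}

This paper concerns the quantum dimer model, which Rokhsar and Kivelson \cite{RK}
introduced as a candidate for a resonating valence bond liquid. Its basis states
are the dimer coverings of the square lattice. The kinetic term rotates a pair of
parallel dimers, and the potential term gives each such pair an energy $V$. At
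$V=1$ the equal-weight superposition of coverings is a ground state, and it has
no crystalline order.

Physicists have long expected that this point is exceptional, and that for $V<1$
the ground state is a crystal. We prove this for all $V\le0$, which is the range
in which our reflection positivity argument applies. It includes $V=0$, where the
Hamiltonian has no small parameter and all coverings have the same potential
energy.

The reason for the order is easy to describe. A covering is a discrete surface.
A classical surface pays about $u^2R^2$ for a tilt $u$ in a box of side $R$. At
$u=1/R$ this is of order one on every scale, so the surface is rough. Crawford,
Ng and Starr \cite{CNS} showed that in ground states of XXZ models a fully
polarized box costs $R^{d+1}$ instead of $R^d$, because the deviation of a
conserved density has to last for an imaginary time of order $R$. The tilt is
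also conserved, and we prove that it costs at least $cu^{5/2}R^3$, however small
$u$ is. At $u=1/R$ this diverges with $R$. The surface is therefore flat, and a
flat surface has to choose a height. That choice breaks the lattice symmetry.

\subsection{Set-up}

Let $L\ge 8$ be even and let $\T_L=(\Z/L\Z)^2$. A \emph{covering} is a set of
edges that contains exactly one edge at each vertex. The Hilbert space has an
orthonormal basis indexed by the coverings of $\T_L$. We write $n_e\in\{0,1\}$
for the occupation of the edge $e$, and identify functions of the covering with
diagonal operators.

A plaquette is labelled by its lower left corner $p=(p_1,p_2)$. The occupations
of its east, west, north and south edges are $n^\sE_p,n^\sW_p,n^\sN_p,n^\sS_p$.
The plaquette is in \emph{state 1} if $n^\sN_p=n^\sS_p=1$ and in \emph{state 2}
if $n^\sE_p=n^\sW_p=1$. The flip operator $T_p$ exchanges these two states and
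annihilates all other coverings. With $P_p=T_p^2$, the Hamiltonian is
\begin{equation}\label{eq:H}
H\,=\,-\sum_p T_p+V\sum_p P_p\, .
\end{equation}
Its lowest eigenvalue is $E_0=E_0(L)$. We write $\langle\cdot\rangle$ for the
expectation in any unit vector with this eigenvalue, and $\PP$ for the
corresponding law of the covering.

In infinite volume we place a qubit on each edge of $\Z^2$. A state $\varrho$ on
the quasi-local algebra is a \emph{dimer state} if
$\varrho\big((\sum_{e\ni x}n_e-1)^2\big)=0$ for each vertex $x$. It is
\emph{periodic} if it is invariant under $M\Z^2$ for some even $M$. Its energy
density $e(\varrho)$ is then the average of $\varrho(-T_p+VP_p)$ over a period
cell. A \emph{periodic ground state} minimizes $e$ among periodic dimer states.
It is \emph{ergodic} if, for some such $M$, the averages of each local observable
over large squares in $M\Z^2$ have vanishing variance.

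The four cosets of $2\Z^2$ will be called \emph{classes}. Constants
$c,C\in(0,\infty)$ depend only on $V$ and may change from line to line.

\subsection{Heights and Crystalline Order}

Put $s(p)=(-1)^{p_1+p_2}$. The height function \cite{Thurston} of a covering of
$\Z^2$ is defined on plaquettes by $h(0)=\frac18$ and
\begin{equation}\label{eq:height}
h(p+e_1)-h(p)=s(p)\big(n^\sE_p-\tfrac14\big),\qquad
h(p+e_2)-h(p)=-s(p)\big(n^\sN_p-\tfrac14\big).
\end{equation}
These increments add up to zero around each vertex. For a covering of $\T_L$ we
use its periodic extension. We will see in \S\ref{sec:complete1} that in a ground
state $h$ is then periodic as well.

For even $R$, let $\bar h_R(p)$ be the average of $h$ over the square
$p+\{0,\dots,R-1\}^2$, and set
\[
\Psi_p\,=\,\exp\big(2\pi i\,\bar h_R(p)\big).
\]
Since $h(p)$ modulo $1$ depends only on the class of $p$, the variable $\Psi_p$
is a function of the dimers in that square. It transforms like the usual complex
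order parameter of a valence bond solid. Precisely (see \S\ref{app:sym}),
\begin{equation}\label{eq:O}
\Psi_p\,=\,(-1)^{p_2}O^{(2)}_p+i\,(-1)^{p_1}O^{(1)}_p ,
\end{equation}
where $O^{(j)}_p$ is the translate by $p$ of a fixed real local function with
$|O^{(j)}|\le1$.

\begin{theorem}\label{thm:torus}
Let $V\le0$. For every even $L\ge8$, every ground state, all plaquettes $p,q$,
and all $R\in\{2,4,8,\dots\}$ with $R\le L/2$,
\begin{equation}\label{eq:flat}
\big\langle (h(p)-h(q))^2\big\rangle\le C,\qquad
\big\langle(\bar h_R(p)-\bar h_R(q))^2\big\rangle\le CR^{-2/5},
\end{equation}
and
\begin{equation}\label{eq:LRO}
\sum_{j=1}^2\Big\langle\Big(\frac1{L^2}\sum_p(-1)^{p_j}O^{(j)}_p\Big)^2\Big\rangle
\,\ge\,1-CR^{-2/5}.
\end{equation}
\end{theorem}

For a fixed large $R$, (\ref{eq:LRO}) is long-range order at the wave vectors
$(\pi,0)$, $(0,\pi)$, uniformly in $L$. The theorem is proved in
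\S\ref{sec:fluct}, using an energy bound proved in \S\ref{sec:energy}. The same
bound controls all periodic ground states in infinite volume, whether or not they
are limits of ground states on tori.

\begin{theorem}\label{thm:infinite}
Let $V\le0$. Every periodic ground state $\varrho$ satisfies
\begin{equation}\label{eq:infinite}
\varrho\big(|h(p)-h(q)|\big)\le C,\qquad
\varrho\big(|\Psi_p-\Psi_q|\big)\le CR^{-1/5}
\end{equation}
for all $p,q$ and all $R\in\{2,4,8,\dots\}$. Ergodic periodic ground states
exist. None of them is invariant under all translations, and each has at least
four distinct images under the symmetries of the lattice.
\end{theorem}

In particular there is no liquid ground state, that is, no translation invariant
ground state with decaying correlations. Theorem \ref{thm:infinite} is the
subject of \S\ref{sec:infinite}.

Finally, here is the cost of a tilt announced above. It is proved in
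\S\ref{sec:tilt}.

\begin{theorem}\label{thm:tilt}
Let $V\le0$. For even $R\le L/2$, $j\in\{1,2\}$ and every $u>0$,
\[
\PP\big(|\bar h_R(p+Re_j)-\bar h_R(p)|\ge uR\big)\,\le\,2\exp\big(-c\,u^{5/2}R^3\big).
\]
\end{theorem}

A brick-wall pattern, in which no plaquette can flip, has $u=\frac12$. So it
fills a given square of side $2R$ with probability at most $2e^{-cR^3}$. This is
the analogue of the upper bound on the emptiness formation probability.

\subsection{Background and Motivation}

The prediction of a crystal goes back to Read and Sachdev \cite{RS2} and Fradkin
and Kivelson \cite{FK}. They related the model to compact electrodynamics in
$2+1$ dimensions, or equivalently to a quantum surface, which should always be
smooth at zero temperature \cite{FW}. See \cite{MR} for a review. The case $V=0$
is of particular interest. It arises from the $SU(N)$ antiferromagnet at large
$N$ \cite{RS1}, and from the fully frustrated Ising model in a weak transverse
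field \cite{MSC}. Numerical studies find crystalline order for $V<1$, although
they disagree about where it is of columnar, plaquette or mixed type
\cite{LCR,RPM,Ban}. At $V=1$ the problem reduces to classical dimers, whose
heights are rough \cite{Kenyon}.

The closest rigorous work is that of Giuliani and Lieb \cite{GL}. They proved
columnar order at low temperature, with monomers allowed, when the kinetic term
is sufficiently weak compared with the attraction. Their method is reflection
positivity, and the reflections we use for dimers come from their paper and from
Heilmann and Lieb \cite{HL}. To our knowledge, order has not previously been
proved outside that regime.

There is a parallel classical question, whether integer-valued surfaces in three
or more dimensions are flat. This is known for the quadratic interaction
\cite{GM} and for Lipschitz functions in high dimension \cite{Peled}. Recent
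progress includes sloped surfaces at low temperature \cite{AGP} and the Ising
interface in $d\ge4$ \cite{JL}. These results do not cover our surface, which has
hard constraints in two directions and is continuous in the third.

From \cite{CNS} we take the role of imaginary time, and the plan of combining
reflections with local changes to a Poisson graphical representation. Two things
have to be added. First, the tilts that matter for us are of size $1/R$, so no
boundary errors can be tolerated. Second, at $V=0$ there is no quadratic term to
which Gaussian domination \cite{FSS,DLS,FILS} could be applied. The new step is
to obtain a substitute from pairs of flips that follow one another quickly.
Turning a bound on the ground state energy into a bound on fluctuations, by way
of a double commutator, is an idea of Kennedy, Lieb and Shastry \cite{KLS}.

Some questions are left open. We do not treat $0<V<1$ or positive temperature,
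and we do not prove a spectral gap. We do not decide which crystal occurs. Our
order parameter involves a box whose size depends on $V$, and we do not show that
the density $\varrho(n_e)$ of a single edge is itself modulated.

\section{The Energy Bound.}\label{sec:energy}

Put $g=-V\ge0$ and
\[
D^1_p=n^\sE_p-n^\sW_p,\qquad D^2_p=n^\sN_p-n^\sS_p .
\]
By (\ref{eq:height}), these are height differences across the plaquette:
\begin{equation}\label{eq:Dh}
h(p+e_1)-h(p-e_1)=s(p)D^1_p,\qquad h(p+e_2)-h(p-e_2)=-s(p)D^2_p .
\end{equation}
For a real field $v=(v^j_p)$ let $B_v=\sum_{j,p}v^j_pD^j_p$. This section proves
that a weak field cannot lower the energy to first order.

\begin{theorem}\label{thm:energy}
For $V\le0$ and every $v$, we have the operator inequality
\begin{equation}\label{eq:energy}
B_v\,\le\,H-E_0+C\,\|v\|_2\,\|v\|_1^{1/2}.
\end{equation}
\end{theorem}

Here is the idea. Up to a constant, the potential term in (\ref{eq:H}) equals
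$\frac g2\sum_{j,p}(D^j_p)^2$. For $g>0$ this suggests Gaussian domination with a
constant of order $1/g$, which says nothing at $g=0$. But a plaquette can flip
from state 2 to state 1 and back within a time $\epsilon$. Such an excursion is
possible only if its east and west edges are both occupied, so it acts like an
attraction of strength $\epsilon$ between them. Using it costs
$\epsilon^{-1}\|v\|_2^2$. It fails to detect the occupations when another event
interferes, and that costs $\epsilon\|v\|_1$. Balancing the two gives
(\ref{eq:energy}).

\subsection{The graphical representation}

Fix $\beta>0$. An \emph{event} consists of a time $t\in(0,\beta)$, a plaquette
$p$, and a type $a\to b$ with $a,b\in\{1,2\}$. Its rate is $1$ if $a\ne b$ and
$g$ if $a=b$. On finite sets of events we use the unnormalized Poisson measure,
in which each event carries the weight $(\text{rate})\,dt$.

A \emph{history} is an initial covering $n(0)$, with counting measure, together
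with a finite set of events. At an event with $a\neq b$ the four edges of the
plaquette change their occupations, and at other times nothing changes. This
defines $n(t)$. The history is \emph{admissible} if every event of type $a\to b$
finds its plaquette in state $a$, and $n(\beta)=n(0)$. Let $\nu$ be the measure
restricted to admissible histories, and let $\cN_p$ be the number of events at
$p$.

For a diagonal operator $U$ and numbers $\theta_p\ge1$, the Dyson series gives
\[
\int e^{\int_0^\beta U(n(t))dt}\prod_p\theta_p^{\cN_p}\,d\nu
\,=\,\tr\exp\Big(\beta U+\beta\sum_p\theta_p(T_p+gP_p)\Big).
\]
Write $\EE$ for expectation under $\nu$ normalized to a probability measure.
Since $\|T_p+gP_p\|\le1+g$, we obtain
\begin{equation}\label{eq:FK}
\EE\, e^{\int_0^\beta B_v\,dt}=\frac{\tr e^{-\beta(H-B_v)}}{\tr e^{-\beta H}},
\qquad
\EE\prod_p\theta_p^{\cN_p}\le\exp\Big(\beta(1+g)\sum_p(\theta_p-1)\Big).
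\end{equation}

Next choose a column $m$. The plaquettes with $p_1\in\{m,m+L/2\}$ form the
\emph{mirror}, and their north and south edges are the \emph{cut edges}. Removing
the cut edges leaves the \emph{right half}, with vertices $m+1\le x_1\le m+L/2$,
and the \emph{left half}. They are exchanged by $x_1\mapsto 2m+1-x_1$.

A history splits into three parts. The part $\omega$ records the initial
occupations of the cut edges and the events on the mirror. The part $\xi_+$
records the initial occupations and the events in the right half. The part
$\xi_-$ does the same for the left half, reflected to the right.

Let $\cW$ be the set of $\omega$ for which the admissibility conditions hold on
the cut edges. For $\omega\in\cW$, put $A(\omega,\xi)=1$ if they hold on the
edges of the right half and each vertex of that half is covered exactly once at
all times. Otherwise put $A(\omega,\xi)=0$. Then (see \S\ref{app:RP})
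\begin{equation}\label{eq:factor}
d\nu\,=\,\one_\cW(\omega)\,A(\omega,\xi_-)\,A(\omega,\xi_+)\,d\omega\,d\xi_-\,d\xi_+ .
\end{equation}
For a bounded real function $F(\omega,\xi)$, define
$\psi_F(\omega)=\int A(\omega,\xi)F(\omega,\xi)\,d\xi$. Then (\ref{eq:factor})
gives reflection positivity in the form
\begin{equation}\label{eq:RP}
\int F(\omega,\xi_-)\,F'(\omega,\xi_+)\,d\nu\,=\,(\psi_F,\psi_{F'})_{L^2(\cW)}.
\end{equation}

\subsection{Excursions on the mirror}

Fix $\epsilon\in(0,1]$, let $\beta$ be a multiple of $\epsilon$, and cut
$(0,\beta)$ into consecutive intervals of length $\epsilon$. Fix a class
$\Gamma$. A \emph{cell} is a pair $c=(p,I)$ with $p\in\Gamma$ and $I$ one of
these intervals.

Let $\cO_c$ be the condition that during $I$ the north and south edges of $p$ are
vacant and there is no event at $p$ or $p\pm e_2$. Define
\[
X^\sE_c=\one_{\cO_c}\,\frac2{\epsilon^2}\iint_{t<t',\ t,t'\in I}
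\one\big\{n^\sE_p(t)=1,\text{ no event at $p+e_1$ in }(t,t')\big\}\,dt\,dt'.
\]
Define $X^\sW_c$ in the same way with $n^\sW_p$ and $p-e_1$. Both take values in
$[0,1]$. An occupied east or west edge forces the north and south edges to be
vacant. Therefore, if there is no event during $I$ at $p$ or at its four
neighbours, then
\begin{equation}\label{eq:Xn}
X^\sE_c=n^\sE_p(t),\qquad X^\sW_c=n^\sW_p(t)\qquad(t\in I).
\end{equation}

Now let $c$ lie on the mirror, so that $\cO_c$ is a condition on $\omega$. Write
$X_c$ for the variable that looks into the right half. This is $X^\sE_c$ on
column $m$ and $X^\sW_c$ on column $m+L/2$. For $\omega\in\cO_c$ and $t<t'$ in
$I$, let $\omega^{t,t'}\in\cW$ be $\omega$ with two extra events at $p$: one of
type $2\to1$ at time $t$, and one of type $1\to2$ at time $t'$. Define an
operator on $L^2(\cW)$ by
\[
(a_c\psi)(\omega)\,=\,\one_{\cO_c}(\omega)\,\frac2{\epsilon^2}
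\iint_{t<t',\ t,t'\in I}\psi(\omega^{t,t'})\,dt\,dt'.
\]
The next lemma shows that multiplication by $X_c$, which concerns the right half,
can be carried out by a bounded operator on the mirror alone.

\begin{lemma}\label{lem:exc}
Let $c$ be a cell on the mirror.
\begin{enumerate}
\item[(a)] $\|a_c\|^2\le2/\epsilon^2$.
\item[(b)] If $c'\neq c$ is on the mirror, $a_c$ commutes with $a_{c'}$ and with
$a_{c'}^*$.
\item[(c)] Let $F$ be a polynomial in variables $X^\sE_{c'},X^\sW_{c'}$ with
$c'\ne c$, each determined by $(\omega,\xi_+)$. Then $a_c\psi_F=\psi_{FX_c}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $(\omega,t,t')\mapsto\omega^{t,t'}$ is injective. It preserves measure,
because flips have rate $1$. The region $t<t'$ has area $\epsilon^2/2$, so the
Cauchy--Schwarz inequality gives (a).

Let $\mathcal E_c$ be the image of this map. It consists of those $\omega\in\cW$
which during $I$ have no event at $p\pm e_2$, and exactly two events at $p$, of
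types $2\to1$ and $1\to2$ in that order. The function $a_c^*\psi$ vanishes off
$\mathcal E_c$. On $\mathcal E_c$ it equals $2/\epsilon^2$ times the value of
$\psi$ with those two events deleted.

Inserting or deleting an excursion in $c$ changes only the events at $p$ and the
occupations of the edges of $p$, and only during $I$. Distinct plaquettes of
$\Gamma$ are not neighbours and share no edge. Hence the operation does not
affect $\cO_{c'}$, $\mathcal E_{c'}$, $X^\sE_{c'}$ or $X^\sW_{c'}$ for
$c'\neq c$. It also commutes with insertion and deletion in $c'$. This proves
(b). It also shows that $F$ in (c) is unchanged by the insertion.

It remains to prove that, for $p_1=m$, $\omega\in\cO_c$, and up to null sets,
\begin{equation}\label{eq:insert}
A(\omega^{t,t'},\xi)=A(\omega,\xi)\,
\one\big\{n^\sE_p(t)=1,\text{ no event at $p+e_1$ in }(t,t')\big\},
\end{equation}
where the indicator is evaluated in $(\omega,\xi)$. The other column is
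symmetric.

Suppose that the left side equals $1$. The east edge of $p$ is occupied just
before $t$. During $(t,t')$ both of its endpoints are covered by cut edges, so
$p+e_1$ is in neither state and has no event. Deleting the two flips leaves the
east edge occupied during $(t,t')$ and changes no other edge of the right half.
Only events at $p$ and $p+e_1$ involve this edge, so the right side equals $1$.

Conversely, suppose that the right side equals $1$. Then the east edge is
occupied throughout $(t,t')$, and no event in that interval involves it.
Replacing it by the two cut edges during $(t,t')$ preserves all the conditions.
This proves (\ref{eq:insert}). Multiplying by $F$ and integrating over $\xi,t,t'$
gives (c).
\end{proof}

\subsection{Removing the field by reflections}

For $u:\Gamma\to[-\frac12,\frac12]$ set
\[
G(u)\,=\,\prod_{c=(p,I)}\big(1+u_pX^\sE_c\big)\big(1-u_pX^\sW_c\big)\,>\,0 .
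\]

\begin{proposition}\label{prop:GD}
$\EE\,G(u)\le\exp\big(6\beta\epsilon^{-3}\|u\|_2^2\big)$.
\end{proposition}

\begin{proof}
Choose a mirror whose column $m$ meets $\Gamma$. Let $F_+$ be the product of the
factors of $G(u)$ whose plaquettes lie in the right half. Let $F_-$ be the
corresponding product for the left half, reflected. For a cell $c=(p,I)$ on the
mirror, put $w_c=u_p$ on column $m$ and $w_c=-u_p$ on column $m+L/2$. This cell
contributes $1+w_cX_c$ on the right and, after reflection, $1-w_cX_c$ on the
left. By (\ref{eq:RP}) and Lemma \ref{lem:exc}(b),(c),
\[
\int G(u)\,d\nu
=\Big(\prod_c(1-w_ca_c)\psi_{F_-},\ \prod_c(1+w_ca_c)\psi_{F_+}\Big)
=\Big(\psi_{F_-},\ \prod_cM_c\,\psi_{F_+}\Big),
\]
where the products run over the cells on the mirror, and
\[
M_c=(1-w_ca_c^*)(1+w_ca_c)=1+w_c(a_c-a_c^*)-w_c^2a_c^*a_c .
\]
The linear term is skew-adjoint, so it enters the norm only at second order:
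\[
\|M_c\|\le\big(1+4w_c^2\|a_c\|^2\big)^{1/2}+w_c^2\|a_c\|^2
\le\exp\big(6w_c^2/\epsilon^2\big).
\]

Let $u^+$ agree with $u$ on the right half, vanish on the mirror, and be odd
under the reflection. Define $u^-$ likewise from the left half. The reflection
preserves $\Gamma$ and exchanges east with west, so
$\|\psi_{F_\pm}\|^2=\int G(u^\pm)\,d\nu$. Put
$\Xi(u)=\exp(-6\beta\epsilon^{-3}\|u\|_2^2)\,\EE\,G(u)$. There are
$\beta/\epsilon$ cells over each plaquette of $\Gamma$, and
$\|u\|_2^2-\frac12\|u^+\|_2^2-\frac12\|u^-\|_2^2$ is the sum of $u_p^2$ over the
mirror. We have therefore shown that
\begin{equation}\label{eq:CS}
\Xi(u)^2\,\le\,\Xi(u^+)\,\Xi(u^-).
\end{equation}

We finish with the usual maximum argument for Gaussian domination. Consider the
finite set of fields with values in $\{0\}\cup\{\pm u_p:p\in\Gamma\}$. Among the
maximizers of $\Xi$ on this set, choose one, $\hat u$, with the smallest support.
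If $\hat u_p\ne0$ for some $p$, apply (\ref{eq:CS}) with $m=p_1$. Both
$\hat u^+$ and $\hat u^-$ are then maximizers. The sizes of their supports add up
to less than twice that of $\hat u$, which is a contradiction. So $\hat u=0$, and
$\Xi(u)\le\Xi(0)=1$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:energy}}

First suppose that $v^2=0$, and that $v=v^1$ is supported on $\Gamma$ with
$|v_p|\le\frac14$. Let $\cN^*_p$ count the events at $p$ and its four neighbours.
The quantity
\[
\Big|\int_ID^1_p\,dt-\epsilon\,(X^\sE_c-X^\sW_c)\Big|
\]
is at most $2\epsilon$. By (\ref{eq:Xn}) it vanishes unless one of those events
falls in $I$. Using $\log(1+x)\ge x-x^2$ for $|x|\le\frac12$, we get
\[
2\int_0^\beta B_v\,dt\,\le\,\log G(2\epsilon v)+8\beta\epsilon\|v\|_2^2
+4\epsilon\sum_p|v_p|\,\cN_p^* .
\]
The last term is $\sum_q\cN_q\log\theta_q$, where
$\log\theta_q=4\epsilon\sum_{|p-q|_1\le1}|v_p|$. At most two plaquettes of
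$\Gamma$ enter this sum, so $\log\theta_q\le2$. Hence
$\sum_q(\theta_q-1)\le4\sum_q\log\theta_q=80\epsilon\|v\|_1$. The Cauchy--Schwarz
inequality, Proposition \ref{prop:GD} and (\ref{eq:FK}) now give
\[
\frac1\beta\log\frac{\tr e^{-\beta(H-B_v)}}{\tr e^{-\beta H}}
\,\le\,16\,\epsilon^{-1}\|v\|_2^2+40(1+g)\,\epsilon\|v\|_1 .
\]
Letting $\beta\to\infty$ along multiples of $\epsilon$, we obtain
\begin{equation}\label{eq:eps}
B_v\,\le\,H-E_0+C\big(\epsilon^{-1}\|v\|_2^2+\epsilon\|v\|_1\big).
\end{equation}
By the symmetry exchanging the coordinates, the same holds with $D^2$ in place of
$D^1$.

Now let $v$ be arbitrary. Its entries of modulus greater than $\frac1{32}$
contribute at most $32\|v\|_2^2$ to $\|B_v\|$. The remaining field is the average
of eight fields of the kind just treated, one for each class and direction. So
(\ref{eq:eps}) holds for all $v$, with a larger $C$. It also holds for
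$\epsilon>1$, because $\|B_v\|\le\|v\|_1$. For $v\neq0$, take
$\epsilon=\|v\|_2\|v\|_1^{-1/2}$. \qed

\section{The Fluctuation Bounds in Theorems \ref{thm:torus} and \ref{thm:tilt}.}
\label{sec:fluct}

We split a height difference into contributions from dyadic scales. Each
contribution is of the form $B_v$, and it changes very little under one flip. We
can therefore bias the ground state towards large values of it at a small cost in
energy. Theorem \ref{thm:energy} limits what such a bias can achieve.

\subsection{Reduction to a single scale}

Let $R$ be even. A real function $f$ on plaquettes is a \emph{test function at
scale $R$} if it is supported in a square of side $2R$, satisfies
$|f|\le R^{-2}$, and sums to zero on each class. We write $h(f)=\sum_pf(p)h(p)$.
On the torus we assume $R\le L/2$, so that the square embeds in $\T_L$.

\begin{lemma}\label{lem:test}
For a test function at scale $R$ we have $h(f)=B_v$, with $v$ supported in the
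same square and
\[
\|v\|_2\le C,\qquad\|v\|_1\le CR .
\]
A flip at $p$ changes $h(f)$ by $\pm f(p)$, and $\sum_pf(p)^2\le4R^{-2}$.
\end{lemma}

\begin{proof}
Each class meets the square in an $R\times R$ array with spacing $2$. On this
array, let $f'$ be the row average of $f$. Then $f-f'$ has zero row sums and $f'$
has zero column sums. Sum by parts along the rows for $f-f'$ and along the
columns for $f'$. The partial sums are at most $2/R$ in modulus, so
(\ref{eq:Dh}) gives $h(f)=B_v$ with $|v^j_p|\le2/R$. By (\ref{eq:height}), a flip
at $p$ changes $h(p)$ by $\pm1$ relative to the other heights. The remaining
claims follow.
\end{proof}

\begin{lemma}\label{lem:sum}
Let $\|\cdot\|$ be the $L^1$ or $L^2$ norm for a random covering, and let
$R_*\geq2$ be a power of two. Suppose that $\|h(f)\|\le KR^{-1/5}$ for all test
functions at all scales $R\in\{2,4,8,\dots,R_*\}$. Then for these $R$ and for
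$|p-q|_\infty\le2R_*$,
\[
\|\bar h_R(p)-\bar h_R(q)\|\le CKR^{-1/5},\qquad\|h(p)-h(q)\|\le 3+CK .
\]
\end{lemma}

\begin{proof}
A square of even side contains equally many plaquettes of each class. Hence
$\bar h_r(p)-\bar h_{2r}(p)$ is $h(f)$ for a test function at scale $r$. So is
$\bar h_r(p)-\bar h_r(p')$ when $|p-p'|_\infty\le r$. Pass from scale $R$ up to
$R_*$ at $p$, move to $q$ in at most two steps, and return to scale $R$. The
resulting geometric series gives the first bound. For the second, take $R=2$ and
use $|h(p)-\bar h_2(p)|\le\frac32$.
\end{proof}

\subsection{The cost of a tilt}\label{sec:tilt}

\begin{proposition}\label{prop:tail}
In every ground state on $\T_L$, for every test function at scale $R\le L/2$ and
every $b>0$,
\[
\PP\big(|h(f)|\ge b\big)\,\le\,2\exp\big(-c\,b^{5/2}R^{1/2}\big).
\]
In particular $\langle h(f)^2\rangle\le CR^{-2/5}$.
\end{proposition}

\begin{proof}
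Write $B=h(f)=B_v$, and let $\phi$ be the ground state vector. For
$0<\alpha\le R^2$ put $S=e^{\alpha B/2}$. By Lemma \ref{lem:test},
\[
\tfrac12\big(ST_pS^{-1}+S^{-1}T_pS\big)=\cosh\big(\alpha f(p)/2\big)\,T_p .
\]
Since $H\phi=E_0\phi$ and $S$ commutes with every $P_p$,
\begin{align*}
(S\phi,(H-E_0)S\phi)
&=\big(\phi,[SHS-\tfrac12(S^2H+HS^2)]\phi\big)\\
&=\sum_p\big(\cosh(\alpha f(p)/2)-1\big)\,(S\phi,T_pS\phi)
\ \le\ \alpha^2R^{-2}\,\|S\phi\|^2 .
\end{align*}
The expectation of $B$ in the normalized vector $S\phi/\|S\phi\|$ is
$\mu(\alpha)=\frac d{d\alpha}\log\langle e^{\alpha B}\rangle$. Theorem
\ref{thm:energy}, applied to $\lambda v$ with $\lambda>0$, gives
\[
\lambda\,\mu(\alpha)\,\le\,\alpha^2R^{-2}+C\lambda^{3/2}R^{1/2}.
\]
With $\lambda=\alpha^{4/3}R^{-5/3}$ this reads
$\mu(\alpha)\le C\alpha^{2/3}R^{-1/3}$. The same bound holds for $\alpha>R^2$,
since $|B|\le CR$. Integrating, we find
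\[
\log\langle e^{\alpha B}\rangle\,\le\,C\alpha^{5/3}R^{-1/3}\qquad(\alpha\ge0).
\]
Apply Markov's inequality with $\alpha=(b/2C)^{3/2}R^{1/2}$, and repeat the
argument for $-f$.
\end{proof}

Theorem \ref{thm:tilt} is the case $h(f)=\bar h_R(p+Re_j)-\bar h_R(p)$, $b=uR$.

\subsection{Completion of the proof of Theorem \ref{thm:torus}}\label{sec:complete1}

The winding number $W_1=h(p+Le_1)-h(p)$ does not depend on $p$ and is unchanged
by flips. The ground state space is therefore spanned by eigenvectors of $W_1$.
By (\ref{eq:Dh}), $2LW_1=\sum_ps(p)D^1_p$. On such an eigenvector, Theorem
\ref{thm:energy} gives $2L\lambda|W_1|\le C\lambda^{3/2}L^2$ for every
$\lambda>0$. So $W_1=0$. The other direction is the same, and $h$ is periodic in
every ground state.

Let $R_*$ be the largest power of two not exceeding $L/2$. Any two plaquettes of
$\T_L$ have representatives with $|p-q|_\infty\le L/2<2R_*$. So Proposition
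\ref{prop:tail} and Lemma \ref{lem:sum} give (\ref{eq:flat}). Finally,
\[
\operatorname{Re}\,\langle\Psi_p\overline{\Psi_q}\rangle
\,\ge\,1-2\pi^2\big\langle(\bar h_R(p)-\bar h_R(q))^2\big\rangle .
\]
Averaging over $p,q$ and using (\ref{eq:O}) proves (\ref{eq:LRO}). \qed

\section{The Bounds (\ref{eq:infinite}) in Theorem \ref{thm:infinite}.}
\label{sec:infinite}

A periodic ground state gives a state on a large torus with excess energy
$o(L^2)$. That state need not be an eigenvector, so the argument of
\S\ref{sec:tilt} does not apply to it. We replace it by an operator inequality,
which we then apply to many boxes at once.

\subsection{An inequality for many boxes}

\begin{proposition}\label{prop:IMS}
Let $f_1,\dots,f_J$ be test functions at scale $R$ whose squares are disjoint in
$\T_L$. Then
\[
\sum_{k=1}^J|h(f_k)|\,\le\,R^{7/5}(H-E_0)+CJR^{-1/5}.
\]
\end{proposition}

\begin{proof}
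We localize according to the signs of $B_k=h(f_k)=B_{v_k}$, as in the IMS formula
\cite{CFKS}. For $\delta>0$, let $\chi(b)$ equal $0$ for $b\ge\delta$, equal
$\pi/2$ for $b\le-\delta$, and be linear in between. Put $K_+=\cos\chi$ and
$K_-=\sin\chi$. Then
\[
K_+^2+K_-^2=1,\qquad b\,\big(K_+(b)^2-K_-(b)^2\big)\ge|b|-\delta .
\]
For $\eta\in\{+,-\}^J$ let $K_\eta=\prod_kK_{\eta_k}(B_k)$, so that
$\sum_\eta K_\eta^2=1$.

The map $Y\mapsto\sum_\eta K_\eta YK_\eta$ fixes diagonal operators. It
multiplies the matrix element of $T_p$ between coverings $n,n'$ by
\[
\prod_k\cos\big(\chi(B_k(n))-\chi(B_k(n'))\big).
\]
By Lemma \ref{lem:test}, the $k$th angle is at most $\pi|f_k(p)|/(4\delta)$ in
modulus. Each row and column of $T_p$ has at most one nonzero entry. Hence
\begin{equation}\label{eq:IMS}
\Big\|\sum_\eta K_\eta HK_\eta-H\Big\|
\,\le\,\frac{\pi^2}{32\delta^2}\sum_{k,p}f_k(p)^2\,\le\,\frac{2J}{\delta^2R^2}.
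\end{equation}

The fields $v_k$ have disjoint supports. So for each $\eta$ and each $\lambda>0$,
Theorem \ref{thm:energy} gives
\[
\lambda\sum_k\eta_kB_k\,\le\,H-E_0+CJ\lambda^{3/2}R^{1/2}.
\]
Multiply on both sides by $K_\eta$, sum over $\eta$, and use (\ref{eq:IMS}):
\[
\lambda\sum_k\big(|B_k|-\delta\big)\,\le\,H-E_0+2J\delta^{-2}R^{-2}+CJ\lambda^{3/2}R^{1/2}.
\]
Take $\delta=R^{-1/5}$ and $\lambda=R^{-7/5}$.
\end{proof}

\subsection{From the plane to the torus}

\begin{lemma}\label{lem:fold}
Let $\varrho$ be a periodic dimer state and $\Lambda=\{1,\dots,L/2\}^2$. There is
a state $\varrho_L$ on the coverings of $\T_L$ which agrees with $\varrho$ on the
edges inside $\Lambda$ and satisfies $\varrho_L(H)=L^2e(\varrho)+O(L)$. Moreover,
$E_0(L)/L^2$ converges to the minimum of $e$, and this minimum is attained by a
translation invariant state.
\end{lemma}

\begin{proof}
Measure the occupations $\zeta$ of the edges leaving $\Lambda$. Let
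$\varrho_\zeta$ be the conditional state on the edges inside $\Lambda$. The torus
is tiled by $\Lambda$ and its three images under $x_1\mapsto1-x_1$ and
$x_2\mapsto1-x_2$. An edge between two tiles joins a vertex to its mirror image,
so it corresponds to an edge leaving $\Lambda$.

Occupy these edges according to $\zeta$, put a reflected copy of $\varrho_\zeta$
on each tile, and average over $\zeta$. Each vertex is then covered exactly once.
On each tile the resulting state is a reflection of $\varrho$, and only $O(L)$
plaquettes do not lie inside a tile. This proves the first assertion, and shows
that $\limsup E_0(L)/L^2\le e(\varrho)$.

Conversely, average ground states on tori over translations, and take a weak
limit along a sequence realizing $\liminf E_0(L)/L^2$. The limit is a translation
invariant dimer state with that energy density.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:infinite}}

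Let $\varrho$ be a periodic ground state with period $M$, and let $f$ be a test
function at scale $R$. For large $L$, we can place $J$ translates of $f$ by
vectors of $M\Z^2$ well inside $\Lambda$, with disjoint squares and with $J/L^2$
bounded away from zero. By Lemma \ref{lem:fold}, $\varrho_L(H)-E_0=o(L^2)$. Take
the expectation of Proposition \ref{prop:IMS} in $\varrho_L$, divide by $J$, and
let $L\to\infty$. This gives
\[
\varrho\big(|h(f)|\big)\,\le\,CR^{-1/5},
\]
with $C$ independent of $\varrho$ and $M$. Lemma \ref{lem:sum}, with $R_*$ as
large as needed, proves (\ref{eq:infinite}).

The $2\Z^2$-invariant ground states form a nonempty compact face of the set of
all $2\Z^2$-invariant states. Its extreme points are therefore extremal invariant
states, and these are ergodic \cite[\S4.3]{BR}.

Let $\varrho$ be any ergodic periodic ground state, and fix $R$ so large that the
second bound in (\ref{eq:infinite}) is at most $\frac12$. The averages of
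$\Psi_q$ over large squares converge in $L^2$ to a constant $z(\varrho)$. So
$\varrho(|\Psi_p-z(\varrho)|)\le\frac12$, and $|z(\varrho)|\ge\frac12$.

By (\ref{eq:sym}) below, the two unit translations and the exchange of
coordinates act on $z$ as
\[
z\mapsto\bar z,\qquad z\mapsto-\bar z,\qquad z\mapsto i\bar z .
\]
No nonzero $z$ is fixed by both of the first two maps, so $\varrho$ is not
translation invariant. The three maps generate a group containing $z\mapsto iz$,
so $\varrho$ has at least four distinct images. \qed

\appendix
\section{Appendix}

\subsection{Reflection positivity for histories}\label{app:RP}

We verify (\ref{eq:factor}). Being in state 1 or state 2 is a conjunction of four
conditions, one for each edge of the plaquette. The occupation of an edge at any
time is determined by its initial value and by the events at its two plaquettes.
Admissibility is thus a conjunction of conditions on single edges, together with
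the requirement that each vertex is initially covered once. If the conditions on
the edges at a vertex hold, every event preserves the number of dimers there. So
we may equally require that each vertex is covered once at all times.

Both plaquettes of a cut edge lie on the mirror, so its conditions involve only
$\omega$. The conditions for an edge or vertex of the right half involve only
$(\omega,\xi_+)$. The reflection fixes each plaquette of the mirror and each cut
edge, and it preserves the types of events. So the conditions for the left half
are the same function of $(\omega,\xi_-)$. Finally, the Poisson measure is a
product over plaquettes. It is nonnegative because $g\ge0$, which is where the
assumption $V\le0$ enters.

\subsection{Symmetries of the order parameter}\label{app:sym}

Write $(\tau_xn)_e=n_{e+x}$, and let $\sigma$ exchange the two coordinates. Each
of $\tau_{e_1}$, $\tau_{e_2}$ and $\sigma$ reverses the signs of the increments in
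(\ref{eq:height}). Modulo $1$ we have $h(0)=\frac18$, $h(e_1)=-\frac18$ and
$h(e_2)=\frac38$. Therefore, up to additive integers independent of $p$,
\[
h(p)\circ\tau_{e_1}=-h(p+e_1),\qquad
h(p)\circ\tau_{e_2}=\tfrac12-h(p+e_2),\qquad
h(p)\circ\sigma=\tfrac14-h(\sigma p).
\]
Averaging over a square and exponentiating gives
\begin{equation}\label{eq:sym}
\Psi_p\circ\tau_{e_1}=\overline{\Psi_{p+e_1}},\qquad
\Psi_p\circ\tau_{e_2}=-\overline{\Psi_{p+e_2}},\qquad
\Psi_p\circ\sigma=i\,\overline{\Psi_{\sigma p}} .
\end{equation}
The first two identities give (\ref{eq:O}), with
$O^{(1)}_p=(\operatorname{Im}\Psi_0)\circ\tau_p$ and
$O^{(2)}_p=(\operatorname{Re}\Psi_0)\circ\tau_p$.

\end{document}
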